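# Learning Gaussian Mixtures with Arbitrary Covariances from Paired Observations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimating a mixture of $k$ Gaussians in $\mathbb R^d$ with unknown covariance matrices has statistical query complexity $d^{\Omega(k)}$. We show that this barrier disappears when the observations come in pairs drawn from the same component. Our algorithm returns a sampler within total variation distance $\varepsilon$ of the truth. Its cost is polynomial in $d$, $k$, $1/\varepsilon$ and the logarithm of a bound on the parameters. It requires no separation, no minimum weight and no relation among the covariance matrices. The procedure rewrites each Gaussian as a linear autoregression on bits, and then alternates a factor analysis of the pairs with least squares along whole paths. We give applications to Markov-switching models, mixtures of stationary processes and Wishart mixtures.

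## 1 Introduction

Finite Gaussian mixtures are a standard description of populations made of unobserved groups. They underlie model-based clustering and the regime-switching models of Hamilton (1989). Their statistical complexity is known: up to logarithmic factors, $kd^2/\varepsilon^2$ observations suffice to estimate a mixture of $k$ Gaussians in $\mathbb R^d$ within total variation distance $\varepsilon$ (Ashtiani et al., 2020). For fixed $k$, polynomial-time algorithms were given by Moitra and Valiant (2010) and, with outliers, by Bakshi et al. (2022).

The exponent in these running times grows with $k$, and this appears unavoidable. Diakonikolas et al. (2017) prove a statistical query lower bound of $d^{\Omega(k)}$ in high dimension, for mixtures with polynomially bounded parameters. Bruna et al. (2021) derive superpolynomial hardness from lattice assumptions.

One response is to restrict the covariances. For a common spherical covariance, Diakonikolas and Kane (2020) obtain quasi-polynomial time, and Do and Dao (2026) obtain a sampler in time polynomial in $d$, $k$ and $1/\varepsilon$. Chen et al. (2025) allow different well-conditioned covariances, but their running time is not fully polynomial. See also the preprint of Chen and Kalavasis (2026) on Gaussian mixtures, whose full text we were unable to consult.

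Another response is to use the fact that data often come in small groups sharing a component, such as repeated measurements on one subject. Shental et al. (2003) fit Gaussian mixtures to such data by the EM algorithm, and Vandermeulen and Scott (2019) study identifiability. The computational question is how large the groups must be to allow fully polynomial time. It has been studied mainly for regression. Kong et al. (2020) and Jain et al. (2024) need some groups of size about $\sqrt k$. Diakonikolas et al. (2025) reach size $k^{\delta}$ for any fixed $\delta>0$ in a list-decodable setting. For Gaussian mixtures with unrestricted covariances, to our knowledge, no constant group size was known to give an exponent independent of $k$. The available guarantee comes from treating a group as one long observation and using the algorithms for fixed $k$.

We prove that groups of size two suffice. In view of the lower bounds above, this is the smallest possible size. The proof has three parts: a polynomial-time learner for paired mixtures of linear autoregressions on bits; an encoding that makes all well-conditioned Gaussians linear in one known set of features; and a localization scheme that makes the dependence on the condition number logarithmic.

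Several ingredients have precedents. The low rank of the covariance between paired views is the basis of spectral contrastive learning (HaoChen et al., 2021). Our telescoping of errors follows Hsu et al. (2012). Kakade et al. (2023) and Liu and Moitra (2025) learn low-rank sequence models from conditional queries, the latter using convex programs to prevent errors from compounding. We have no such queries, and we refit the whole path at each step, as in full-information estimation (Rawlings et al., 2017). We add tests from counterexamples, as in Angluin (1987), and count rounds by the usual determinant potential (Abbasi-Yadkori et al., 2011). The encoding is a discrete form of stochastic localization (Eldan, 2013; El Alaoui and Montanari, 2022). Gaussian reweighting of a mixture appears in Brubaker and Vempala (2008), and recursive preconditioning in Kamath et al. (2019).

Section 2 presents the model and the guarantees. Section 3 describes the estimator, Section 4 applies it to unpaired data, and Section 5 concludes. The formal statements and their proofs are in the Appendices.

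***Notations.*** We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_*$ for the nuclear norm, and $\preceq$ for the positive semidefinite order. The total variation distance is $\mathrm{TV}(P,P')=\frac12\|P-P'\|_1$. The symbol $\otimes$ denotes the Kronecker product, a product measure, or the joint law formed from a marginal and a kernel. For a bit string $x$, $x_{1:s}$ is its prefix of length $s$, and $x0$, $x1$ are its two extensions. Costs count observations and operations on real numbers. Uniform and Gaussian draws, exponentials and symmetric eigendecompositions are treated as primitives of polynomial cost.

## 2 Paired mixture model

We observe independent copies of
$$
(X,X')\sim\sum_{i,j=1}^k\Omega_{ij}\,P_i\otimes P_j,\qquad P_i=\mathcal N(\mu_i,\Sigma_i)\ \text{on }\mathbb R^d. \tag{2.1}
$$
The symmetric matrix $\Omega$ is the joint law of two unobserved labels. Its row sums are $w_i>0$, so that $X$ has law $P=\sum_iw_iP_i$.

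The pairs are *exact* if $\Omega=\mathrm{diag}(w)$. More generally, they are *$\gamma$-persistent* if $\Omega\succeq\gamma\,\mathrm{diag}(w)$, with $0<\gamma\le1$. This holds, for instance, if a fraction $\gamma$ of the pairs is exact and the others have independent labels.

For $\kappa\ge1$, we call $\mathcal N(\mu,\Sigma)$ *$\kappa$-regular* if
$$
\|\mu\|^2\le\kappa,\qquad \kappa^{-1}I\preceq\Sigma\preceq\kappa I.
$$
The algorithm is given $k\ge2$, $\gamma$, $\varepsilon\in(0,1)$, and a $\kappa$ for which all components are regular. An upper bound on $k$ is enough, since a label can be split by a coin shared within the pair.

We estimate the conditional law of $X'$ given $X=x$. It has the form $\Pi(x,\cdot)=\sum_j\pi_j(x)P_j$, where $\pi_j(x)$ is the conditional probability that the second label is $j$. An estimator $\widehat\Pi$ is a randomized program that takes $x$ and returns a point without using further data. Its risk is
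$$
\mathcal R(\widehat\Pi)=\int \mathrm{TV}\big(\widehat\Pi(x,\cdot),\Pi(x,\cdot)\big)P(dx)=\mathrm{TV}(P\otimes\widehat\Pi,\,P\otimes\Pi).
$$
Our main result is that $\mathbb E\,\mathcal R(\widehat\Pi)\le\varepsilon$ is attained at the following costs, for training and for each subsequent draw:
$$
\begin{aligned}
&\mathrm{poly}(d,k,1/\varepsilon,\log\kappa)&&\text{for exact pairs (Theorem C.1)},\\
&\mathrm{poly}(d,k,1/\varepsilon,\kappa,1/\gamma)&&\text{for $\gamma$-persistent pairs (Theorem B.1)}.
\end{aligned}
$$

This solves the density estimation problem. Store fresh observations $X_1,\dots,X_m$ from $P$ and set $\widehat P=m^{-1}\sum_l\widehat\Pi(X_l,\cdot)$. The variable $\pi_j(X)$ has mean $w_j$ and variance at most $w_j$. Hence $m^{-1}\sum_l\Pi(X_l,\cdot)$ is at expected distance at most $\sum_j\sqrt{w_j/m}\le\sqrt{k/m}$ from $P$. For $m\ge k/\varepsilon^2$, the triangle inequality gives
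$$
\mathbb E\,\mathrm{TV}(\widehat P,P)\le2\varepsilon,\qquad \mathbb E\,\mathrm{TV}(\widehat P\otimes\widehat\Pi,\,P\otimes\Pi)\le3\varepsilon. \tag{2.2}
$$
We thus obtain samplers for the mixture and for the pair law (2.1). By Markov's inequality, the guarantees hold with probability $1-\delta$ at a cost polynomial in $1/\delta$.

The estimator has three stages.

**Stage 1.** Encode each observation as a bit string that is nearly a linear autoregression under every component.

**Stage 2.** Learn the mixture of autoregressions from the encoded pairs, and decode.

**Stage 3.** When $\kappa$ is large, run Stages 1 and 2 in local coordinate systems that are refined successively.

## 3 Estimation

### 3.1 Encoding as an autoregression

Let $c$ be a universal integer, fixed in Appendix B. Let $Q$ be the least integer exceeding both $100dk\kappa/(\gamma\varepsilon)$ and a large universal constant. Set
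$$
\eta=Q^{-c-18},\qquad T=dQ^4/\eta^2,\qquad L=TQ.
$$
Let $j(t)$ run cyclically through $1,\dots,d$. Given $X$, draw independent standard normal variables $\zeta_1,\dots,\zeta_T$ and form
$$
\xi_t=\eta X_{j(t)}+\zeta_t,\qquad S_{t,j}=\eta\sum_{s<t,\ j(s)=j}\xi_s .
$$
Record each $\xi_t$ by $Q$ successive bisections of $[-Q,Q)$, writing $1$ for the upper half. Values outside this interval go to the nearest cell. This produces $Y=\mathrm{enc}(X)\in\{0,1\}^L$.

Let $\bar S_t$ be $S_t$ with each $\xi_s$ replaced by the left endpoint of its final cell. The decoder $\mathrm{dec}(Y)$ draws a point from $\mathcal N(Q^{-4}\bar S_{T+1},Q^{-4}I)$.

Consider a prefix whose next bit belongs to $\xi_t$. It determines $\bar S_t$ and the current cell $[\xi_-,\xi_-+\omega)$, whose width depends only on the length of the prefix. Write $\xi_-=\eta(l+v_0)$ with $l\in\mathbb Z$ and $v_0\in[0,1)$. Let $(v_1,\dots,v_d)$ be $Q^{-6}\bar S_t$ clipped to $[-1,1]^d$. The features of the prefix are all the products
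$$
\mathbf 1\{l=l'\}\times\big(\text{a monomial of degree at most $c$ in }v_0,\dots,v_d\big),\qquad -Q/\eta\le l'<Q/\eta. \tag{3.1}
$$

### 3.2 Estimation of the autoregressive mixture

In this subsection the $P_i$ are laws on $\{0,1\}^L$, and $(Y,Y')$ follows (2.1) with these components. For each prefix $x$ of length $t<L$, we suppose that
$$
P_i(1\mid x)=\theta_{i,t}^\top\varphi_t(x),\qquad \varphi_t(x)\in[-1,1]^D,\qquad\|\theta_{i,t}\|\le B, \tag{3.2}
$$
with known features $\varphi_t$ and a known bound $B\ge1$.

Since $\Omega$ is positive definite and its entries sum to one, there is a basis $e_1,\dots,e_k$ of $\mathbb R^k$ with
$$
e_i^\top e_j=\Omega_{ij},\qquad \sum_ie_i=e:=(1,0,\dots,0)^\top.
$$
We call it an *embedding*. It is unique up to an orthogonal map fixing $e$.

A *test* is a possibly randomized function $f$ of $Y$ with values in $[-1,1]$. Its *loading* is $h(f)=\sum_i(\mathbb E_if)e_i$. With independent randomization in the two members of a pair,
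$$
e^\top h(f)=\mathbb Ef(Y),\qquad h(f)^\top h(f')=\mathbb E[f(Y)f'(Y')]. \tag{3.3}
$$

Put $n=k(D+2)$ and $\psi_t(Y)=(\varphi_t(Y_{1:t}),1,Y_{t+1})$. An *instrument at time $t$* is a randomized map $g$ from $\{0,1\}^t$ to the unit ball of $\mathbb R^n$. Its moment matrix is
$$
G_t(g)=\sum_i\mathbb E_i\big[(\psi_t(Y)\otimes e_i)\,g(Y_{1:t})^\top\big]\in\mathbb R^{n\times n}.
$$
The blocks of $G_t(g)$ are the loadings of the tests $\psi_{t,j}g_l$. Each has norm at most one by (3.3), so $\|G_t(g)\|_F\le n$. Set
$$
\varepsilon_0=\Big(\frac{\varepsilon}{30k}\Big)^2,\quad R=\frac{2\sqrt{Ln}}{\varepsilon_0},\quad \beta=\sqrt{\frac{1+B^2}{\gamma}},\quad\lambda=\frac{\varepsilon_0}{6kL^2\beta R}.
$$
We keep lists of instruments $\mathcal G_0,\dots,\mathcal G_{L-1}$, initially empty.

**Step 1.** From fresh pairs, estimate all the loadings in the matrices $G_t(g)$, $g\in\mathcal G_t$, by the factor analysis of Lemma A.2, with total squared error at most $\lambda^2$. Form
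$$
M_t=\lambda^2I_n+\sum_{g\in\mathcal G_t}\widehat G_t(g)\widehat G_t(g)^\top .
$$

**Step 2.** These matrices define a tree of prefixes with masses $q(x)$, starting from $q(\emptyset)=1$. At a node $x$ of length $t<L$ with $q(x)>0$, solve the least squares problem
$$
J(x)=\min_{b_0,\dots,b_t\in\mathbb R^k}\ \sum_{s=0}^t\|z_s\|^2,\qquad z_s=\frac{M_s^{-1/2}\big(\varphi_s(x_{1:s})\otimes a_s,\ a_s,\ b_s\big)}{q(x_{1:s})}. \tag{3.4}
$$
Here $a_0=e$, and $a_{s+1}$ equals $b_s$ if $x_{s+1}=1$ and $a_s-b_s$ if $x_{s+1}=0$. Denote the optimal $z_s$ by $z_s(x)$.

If $J(x)\le R^2$, the node is *internal*. Its children receive
$$
\widehat u(x1)=b_t,\qquad\widehat u(x0)=a_t-b_t,
$$
$$
q(x1)=\min\{q(x),(e^\top b_t)_+\},\qquad q(x0)=q(x)-q(x1).
$$
Every other node is a leaf. Let $\mathcal S$ be the set of leaves of length less than $L$. The tree is never stored: following one branch requires at most $L$ problems (3.4). To *descend* is to move repeatedly from $x$ to its child $xo$ with probability $q(xo)/q(x)$.

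**Step 3.** Estimate $q(\mathcal S)$ within $\varepsilon_0$ by repeated descents from the root. If the estimate is at most $2\varepsilon_0$, go to Step 4. Otherwise add the following instrument $g_s$ to each list $\mathcal G_s$ and return to Step 1.

Given a node $y$ of length $s$ with $q(y)>0$, descend from $y$ to a leaf $x$, possibly $y$ itself. If $x\in\mathcal S$, set $g_s(y)=z_s(x)/\sqrt{J(x)}$. In all other cases, including prefixes outside the tree, set $g_s(y)=0$. Evaluating $g_s$ uses only the matrices of the round in which it was created. It calls no earlier instrument.

**Step 4.** Set $\widehat u(y)=0$ for strings of length $L$ outside the tree, and define
$$
\widehat p(y,y')=\big(\widehat u(y)^\top\widehat u(y')\big)_+,\qquad V=4R\max_t\|M_t\|^{1/2}.
$$
To draw from $\widehat\Pi(y,\cdot)$, descend from the root. If an internal node $x$ of length $L-1$ is reached, append a fair bit to obtain $y'$, and accept it with probability $2\widehat p(y,y')/(q(x)\|\widehat u(y)\|V)$. Make at most $\lceil4\sqrt k\,V/\varepsilon_0^2\rceil$ attempts. Return a fixed string if they all fail or if $\widehat u(y)=0$.

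### 3.3 Treatment of ill-conditioned components

A *frame* is a nondegenerate Gaussian used as a coordinate system. For a frame $F$, change coordinates so that $F=\mathcal N(0,I)$ and take a large number $s$. Keep each exact pair with probability $\chi(X)\chi(X')$, where
$$
\chi(x)=\exp\big(-\|x\|^2/(2s)\big),
$$
and add independent $\mathcal N(0,I/s)$ noise to both members. The retained pairs again follow a Gaussian mixture, now with well-conditioned covariances. Components that resemble $F$ are almost unchanged. Applying Stages 1 and 2 to the retained pairs gives the *local fit* $\widehat\Pi_F$.

A list of frames yields a global estimator: given $x$, select a frame by the rule of Lemma C.4 and use its local fit. Conversely, an estimator $\widehat\Pi$ yields new frames: take a fresh observation $x$, draw $d+1$ points from $\widehat\Pi(x,\cdot)$, and use their empirical mean and covariance.

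We first add noise of variance $\kappa$ to the data, so that one frame serves all components. We then alternate the two operations while halving the added variance. After $O(1+\log\kappa)$ repetitions the noise can be removed. The constants are specified in Appendix C.

## 4 Applications to unpaired data

Below, $N$ is the number of pairs required by the relevant theorem and by (2.2). Constant multiples of $\varepsilon$ are absorbed by rescaling.

### 4.1 Markov-switching models

Let $(Z_t)$ be a stationary Markov chain on $k$ states with mixing time at most $t_{\rm mix}$. Suppose that it stays in each state with probability at least $(1+\gamma)/2$. Given the chain, let the $X_t\sim\mathcal N(\mu_{Z_t},\Sigma_{Z_t})$ be independent, with $\kappa$-regular laws. Then the law of $X_t$ can be learned from one trajectory at cost $\mathrm{poly}(d,k,1/\varepsilon,\kappa,1/\gamma,t_{\rm mix})$.

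Indeed, the transition matrix equals $\frac{1+\gamma}2I+\frac{1-\gamma}2U$, where $U$ is stochastic and preserves the stationary law $w$. Since $U$ is a contraction of $L^2(w)$, we have $\mathbb E[a(Z_t)a(Z_{t+1})]\ge\gamma\,\mathbb Ea(Z_t)^2$ for every function $a$. Two consecutive observations, in random order, thus form a $\gamma$-persistent pair. Moreover, $N$ such pairs separated by $t_{\rm mix}\lceil\log_2(N/\varepsilon)\rceil$ steps are within $\varepsilon$ of independent pairs, so Theorem B.1 applies. With independent regimes, the same task is subject to the lower bounds of Section 1.

### 4.2 Mixtures of stationary processes

Suppose that each observed trajectory follows one of $k$ stationary Gaussian processes in $\mathbb R^d$. Assume that their windows of length $m$ are $\kappa$-regular, and that their absolute regularity coefficients at lags $l\ge\tau$ are at most $2^{-l/\tau}$. Two windows separated by $\tau\lceil\log_2(N/\varepsilon)\rceil$ steps are within $\varepsilon/N$ of an exact pair. By Theorem C.1, the law of a window can be learned in polynomial time from trajectories of length $2m+O(\tau\log(N/\varepsilon))$.

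This covers stable Gaussian linear dynamical systems. Chen and Poor (2022) and Bakshi et al. (2023) recover the parameters of such mixtures under separation or nondegeneracy conditions. Neither condition is needed to learn the window law.

### 4.3 Wishart mixtures

Let $W$ follow a mixture of $k$ Wishart laws with $2\nu$ degrees of freedom, $\nu\in\mathbb N$, and scale matrices between $\kappa^{-1}I$ and $\kappa I$. Factor $W=A^\top A$ with $A\in\mathbb R^{2\nu\times d}$, and multiply $A$ on the left by a Haar orthogonal matrix. Given the component, the resulting rows are independent centered Gaussians, by rotational invariance (Dharamshi et al., 2025). The two halves of the matrix form an exact pair. Theorem C.1 and (2.2) therefore learn the law of $W$ from ordinary samples at cost $\mathrm{poly}(\nu,d,k,1/\varepsilon,\log\kappa)$.

## 5 Conclusion

A second observation from the same component makes Gaussian mixtures with arbitrary nondegenerate covariances learnable in fully polynomial time. For polynomially bounded parameters, a weak persistence of the label is enough.

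The estimator is improper: it returns a sampler and does not estimate the individual components. Its exponents are large, and the analysis assumes real arithmetic and a correctly specified model. Three questions remain. The first is whether outliers can be tolerated. The second is whether the dependence on $\kappa$ can be made logarithmic for persistent pairs. The third is whether pairs suffice for other exponential families, such as Ising models.

## A Properties of the autoregressive estimator

We use the notation of Subsection 3.2.

**Assumption 1.** The pairs $(Y,Y')$ are $\gamma$-persistent, and (3.2) holds for every prefix, with right-hand side in $[0,1]$.

Let $r_0$ be the least positive integer $r$ with $2^r>(1+rn^2/\lambda^2)^{Ln}$, so that $r_0=O(Ln\log(Ln/\lambda))$. The algorithm returns a fixed kernel if it has not reached Step 4 after $r_0$ rounds. Each estimate in Steps 1 and 3 is computed with failure probability at most $\varepsilon_0/(2r_0)$.

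**Theorem A.1.** *Under Assumption 1, Steps 1–4 give $\mathbb E\,\mathcal R(\widehat\Pi)\le\varepsilon$. There is a universal integer $C_0$ such that, on every input, training and one draw use at most $(LDBk/(\gamma\varepsilon))^{C_0}$ pairs, operations and feature evaluations.*

Write $P_i(x)$ for the probability of the prefix $x$, and put $u(x)=\sum_iP_i(x)e_i$. Then $u(\emptyset)=e$ and $e^\top u(x)=P(x)$. The probability of a pair of strings is $u(y)^\top u(y')$.

For $v=\sum_i\alpha_ie_i$, define $\ell_i(v)=\sqrt{w_i}\,\alpha_i$. Since $\gamma\,\mathrm{diag}(w)\preceq\Omega\preceq\mathrm{diag}(w)$,
$$
\gamma\sum_i\ell_i(v)^2\le\|v\|^2\le\sum_i\ell_i(v)^2. \tag{A.1}
$$
We also use the following consequence of the triangle inequality. For nonnegative measures $f,f'$ with positive masses $|f|,|f'|$,
$$
|f|\,\mathrm{TV}\big(f/|f|,\,f'/|f'|\big)\le\|f-f'\|_1. \tag{A.2}
$$

**Lemma A.2.** *Given tests $f_1,\dots,f_m$ and $\lambda,\delta\in(0,1)$, one can compute vectors $\widehat h(f_a)$ at cost $\mathrm{poly}(m,k,1/\lambda,1/\delta)$ such that, with probability at least $1-\delta$, some embedding satisfies $\sum_a\|\widehat h(f_a)-h(f_a)\|^2\le\lambda^2$.*

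*Proof.* Let $A\in\mathbb R^{(k-1)\times m}$ contain the last $k-1$ coordinates of the loadings. By (3.3), their first coordinates are the means $\mathbb Ef_a$, and $\Gamma=A^\top A$ has entries $\mathrm{Cov}(f_a(Y),f_b(Y'))$. By Hoeffding's inequality, polynomially many pairs estimate the means with total squared error at most $\lambda^2/2$. They also give a symmetric $\widehat\Gamma$ with $\|\widehat\Gamma-\Gamma\|_F\le\lambda^2/(4\sqrt{2k})$.

Let $\widehat A^\top\widehat A$, with $\widehat A\in\mathbb R^{(k-1)\times m}$, be a positive semidefinite matrix of rank at most $k-1$ nearest to $\widehat\Gamma$ in Frobenius norm. Then
$$
\|\widehat A^\top\widehat A-\Gamma\|_*\le2\sqrt{2k}\,\|\widehat\Gamma-\Gamma\|_F\le\lambda^2/2.
$$
Write $|A|=(A^\top A)^{1/2}$. Polar decomposition gives $\|\widehat AA^\top\|_*\ge\mathrm{tr}(|\widehat A||A|)$. Minimizing over orthogonal matrices $U$,
$$
\min_U\|\widehat A-UA\|_F^2=\|\widehat A\|_F^2+\|A\|_F^2-2\|\widehat AA^\top\|_*\le\big\||\widehat A|-|A|\big\|_F^2\le\lambda^2/2.
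$$
The last step is the inequality $\|S^{1/2}-S'^{1/2}\|_F^2\le\|S-S'\|_*$ for positive semidefinite matrices (Powers and Størmer, 1970). Stack the estimated means on $\widehat A$, and rotate the embedding by $\mathrm{diag}(1,U)$. ∎

In the next two lemmas, Step 1 of the current round is assumed to have succeeded, and we use the embedding supplied by Lemma A.2.

**Lemma A.3.** *We have*
$$
\sum_{y\in\{0,1\}^L}\|\widehat u(y)-u(y)\|\le\varepsilon_0+\sqrt{k\,(q(\mathcal S)+\varepsilon_0)}.
$$

*Proof.* Define a linear form on $\mathbb R^n=(\mathbb R^k)^{D+2}$ by
$$
C_{i,s}(v_1,\dots,v_{D+2})=\ell_i(v_{D+2})-\sum_{j\le D}\theta_{i,s,j}\,\ell_i(v_j).
$$
Its norm is at most $\beta$ by (A.1). For every instrument $g$, (3.2) gives
$$
C_{i,s}G_s(g)=\sqrt{w_i}\,\mathbb E_i\big[(Y_{s+1}-\theta_{i,s}^\top\varphi_s(Y_{1:s}))\,g(Y_{1:s})^\top\big]=0.
$$
Consequently,
$$
C_{i,s}M_sC_{i,s}^\top=\lambda^2\|C_{i,s}\|^2+\sum_{g\in\mathcal G_s}\|C_{i,s}(\widehat G_s(g)-G_s(g))\|^2\le2\lambda^2\beta^2.
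$$

Let $y$ be a child of an internal node $x$ of length $t$. Take the solution of (3.4) at $x$ and put $a_{t+1}=\widehat u(y)$. Since $\|z_s(x)\|\le R$, the Cauchy–Schwarz inequality bounds $|\ell_i(b_s)-P_i(1\mid y_{1:s})\ell_i(a_s)|$ by $\rho\,q(y_{1:s})$, where $\rho=\sqrt2\lambda\beta R$. For either value of $y_{s+1}$, it follows that
$$
|\ell_i(a_{s+1})-P_i(y_{s+1}\mid y_{1:s})\,\ell_i(a_s)|\le\rho\,q(y_{1:s}).
$$
The numbers $\ell_i(u(y_{1:s}))$ obey this recursion without error and have the same initial value. Therefore
$$
|\ell_i(\widehat u(y)-u(y))|\le\rho\sum_{s=0}^tq(y_{1:s})\prod_{r=s+1}^tP_i(y_{r+1}\mid y_{1:r}).
$$
Sum over the nodes $y$ of length $t+1$. For fixed $s$, the product sums to at most one over $y_{s+2},\dots,y_{t+1}$. The bit $y_{s+1}$ takes two values, and the masses $q(y_{1:s})$ sum to at most one. Summing also over $i$ and using (A.1),
$$
\sum_{\text{nodes $y$ of length }t+1}\|\widehat u(y)-u(y)\|\le2kL\rho\le\frac{\varepsilon_0}{2L}. \tag{A.3}
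$$

At an internal node,
$$
|q(x0)-P(x0)|+|q(x1)-P(x1)|\le|q(x)-P(x)|+2\|\widehat u(x1)-u(x1)\|.
$$
Indeed, if $e^\top\widehat u(x1)$ were equal to $P(x1)$, the left side would equal $|q(x)-P(x)|$, and clipping is 1-Lipschitz. Summing over internal nodes and using (A.3) gives $\sum_{\text{leaves}}|q(x)-P(x)|\le\varepsilon_0$. In particular, $P(\mathcal S)\le q(\mathcal S)+\varepsilon_0$.

The strings of length $L$ outside the tree are the extensions of $\mathcal S$. Their contribution to the sum in the lemma is at most $\sum_i\sqrt{w_i}P_i(\mathcal S)\le\sqrt{kP(\mathcal S)}$. The remaining strings are covered by (A.3). ∎

Now define
$$
M_s^*=\lambda^2I+\sum_{g\in\mathcal G_s}G_s(g)G_s(g)^\top,\qquad \Phi=\prod_{s<L}\det(M_s^*/\lambda^2).
$$
A change of embedding conjugates each $M_s^*$ by an orthogonal matrix. Thus $\Phi$ depends only on the lists of instruments.

**Lemma A.4.** *If $q(\mathcal S)\ge\varepsilon_0$, adding the instruments of Step 3 at least doubles $\Phi$.*

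*Proof.* For $y$ of length $s$, put $W(y)=(\varphi_s(y)\otimes u(y),u(y),u(y1))$. Then $G_s(g)=\sum_yW(y)\,\mathbb E[g(y)]^\top$.

Fix $x\in\mathcal S$ of length $t$ with $q(x)>0$. The vectors $(z_0,\dots,z_t)$ allowed in (3.4) form an affine space, and $z(x)$ is its point of minimal norm. Its inner product with every point of that space is therefore $J(x)$. The choice $a_s=u(x_{1:s})$, $b_s=u(x_{1:s}1)$ is allowed, so
$$
\sum_{s=0}^t\frac{z_s(x)^\top M_s^{-1/2}W(x_{1:s})}{q(x_{1:s})}=J(x).
$$
A descent from $x_{1:s}$ ends at $x$ with probability $q(x)/q(x_{1:s})$. Multiplying the identity by $q(x)/\sqrt{J(x)}$ and summing over $x$ yields
$$
\sum_{s<L}\mathrm{tr}\big(M_s^{-1/2}G_s(g_s)\big)=\sum_{x\in\mathcal S,\ q(x)>0}q(x)\sqrt{J(x)}\ge R\varepsilon_0=2\sqrt{Ln}.
$$
By the Cauchy–Schwarz inequality, $\sum_s\|M_s^{-1/2}G_s(g_s)\|_F^2\ge4$.

The accuracy of Step 1 implies, for every $v$,
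$$
v^\top M_s^*v\le3\lambda^2\|v\|^2+2\sum_{g\in\mathcal G_s}\|\widehat G_s(g)^\top v\|^2\le3v^\top M_sv.
$$
Since $\det(I+AA^\top)\ge1+\|A\|_F^2$, the potential is multiplied by at least
$$
1+\sum_s\|(M_s^*)^{-1/2}G_s(g_s)\|_F^2\ge1+4/3.\qquad∎
$$

*Proof of Theorem A.1.* With probability at least $1-\varepsilon_0$, all the estimates succeed. Work on this event. Initially $\Phi=1$. After $r$ additions, Lemma A.4 gives $2^r\le\Phi\le(1+rn^2/\lambda^2)^{Ln}$. Hence Step 4 is reached within $r_0$ rounds, and then $q(\mathcal S)\le3\varepsilon_0$.

Lemma A.3 gives $\sum_y\|\widehat u(y)-u(y)\|\le3\sqrt{k\varepsilon_0}\le1$. Moreover $\sum_y\|u(y)\|\le\sum_i\sqrt{w_i}\le\sqrt k$, so $\sum_y\|\widehat u(y)\|\le2\sqrt k$. Therefore
$$
\sum_{y,y'}|\widehat p(y,y')-u(y)^\top u(y')|\le\delta_1:=9k\sqrt{\varepsilon_0}.
$$

For a child $y'$ of an internal node $x$, (3.4) gives $\|\widehat u(y')\|\le Vq(x)/2$. The acceptance probabilities in Step 4 are thus at most one. Put $\widehat p(y)=\sum_{y'}\widehat p(y,y')$. An attempt succeeds with probability $\widehat p(y)/(\|\widehat u(y)\|V)$, and an accepted string has law $\widehat p(y,\cdot)/\widehat p(y)$. By (A.2), this law contributes at most $\delta_1$ to the risk.

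The set where $\widehat p(y)<P(y)/2$ has $P$-probability at most $2\delta_1$. The set where $\|\widehat u(y)\|>2\sqrt k\,P(y)/\varepsilon_0$ has $P$-probability at most $\varepsilon_0$. Outside these sets, an attempt succeeds with probability at least $\varepsilon_0/(4\sqrt k\,V)$. All attempts then fail with probability at most $e^{-1/\varepsilon_0}\le\varepsilon_0$. Altogether,
$$
\mathbb E\,\mathcal R(\widehat\Pi)\le3\delta_1+3\varepsilon_0\le30k\sqrt{\varepsilon_0}=\varepsilon.
$$

There are at most $r_0$ rounds and $r_0Ln(D+2)$ tests. Each test is evaluated by solving at most $L$ problems (3.4). The tests are bounded, so $\|M_t\|$ and $V$ are polynomially bounded on every input. This proves the cost bound. ∎

## B Gaussian components with bounded parameters

**Assumption 2.** Model (2.1) holds with $\gamma$-persistent pairs and $\kappa$-regular components.

**Theorem B.1.** *Under Assumption 2, there is an estimator with $\mathbb E\,\mathcal R(\widehat\Pi)\le\varepsilon$. Its training and sampling costs are $\mathrm{poly}(d,k,1/\varepsilon,\kappa,1/\gamma)$ on every input.*

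We use the bound
$$
\mathrm{TV}\big(\mathcal N(\mu,\Sigma),\mathcal N(\mu',\Sigma')\big)\le\tfrac12\|\Sigma^{-1/2}(\mu-\mu')\|+\tfrac32\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_F. \tag{B.1}
$$
The first term follows from Pinsker's inequality, and the second from Theorem 1.1 of Devroye et al. (2018).

*Proof of Theorem B.1.* Use the encoding of Subsection 3.1 with $c=10C_0+7$. Call a quantity *negligible* if it is at most $Q^{O(1)}2^{-Q}$, with a universal exponent. Since $Q$ exceeds a large universal constant, such quantities are smaller than every fixed negative power of $Q$ needed below.

*(i) Conditional laws.* Fix a component $\mathcal N(\mu,\Sigma)$. Let $\Lambda_t$ be diagonal with entries $\eta^2\#\{s<t:j(s)=j\}$, and put $V_t=(\Sigma^{-1}+\Lambda_t)^{-1}\preceq\kappa I$. Then
$$
X\mid\xi_1,\dots,\xi_{t-1}\ \sim\ \mathcal N\big(V_t(\Sigma^{-1}\mu+S_t),V_t\big). \tag{B.2}
$$
The conditional law of $\xi_t$ is therefore $\mathcal N(\eta(\alpha_t+\beta_t^\top S_t),\sigma_t^2)$, with deterministic coefficients satisfying
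$$
|\alpha_t|\le\kappa^{5/2},\qquad\|\beta_t\|\le\kappa,\qquad1\le\sigma_t^2\le2.
$$
In particular,
$$
1+|\alpha_t|+Q^6\|\beta_t\|_1\le Q^7. \tag{B.3}
$$

Define a law $P^\flat$ on strings as follows. Given the earlier blocks, block $t$ encodes a draw from $\mathcal N(m_t,\sigma_t^2)$ conditioned on $[-Q,Q)$, where
$$
m_t=\eta\big(\alpha_t+Q^6\beta_t^\top(v_1,\dots,v_d)\big),\qquad |m_t|\le1.
$$
Couple this process sequentially with the true one. Each $S_{t,j}$ is Gaussian with absolute mean and standard deviation at most $Q^5$. Hence the probability that some $|S_{t,j}|$ exceeds $Q^6$ is negligible. As long as this has not happened and the earlier draws agree, $\|\bar S_t-S_t\|_\infty\le2QT2^{-Q}$, and the two conditional means differ negligibly. Conditioning on $[-Q,Q)$ also has a negligible effect. Summing over $t$, the law of $\mathrm{enc}(X)$ is negligibly far from $P^\flat$.

*(ii) Linearization.* Under $P^\flat$, with current cell $[\xi_-,\xi_-+\omega)$, the next bit equals one with probability $H(\xi_--m_t)$, where
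$$
H(z)=\frac{\int_{\omega/2}^{\omega}e^{-y^2/(2\sigma_t^2)}e^{-zy/\sigma_t^2}\,dy}{\int_0^{\omega}e^{-y^2/(2\sigma_t^2)}e^{-zy/\sigma_t^2}\,dy}.
$$
This function depends only on the component and on the position in the string. We have $\omega\le2Q$. For complex $z$ with $|\mathrm{Im}\,z|\le1/(2Q)$, the argument of the integrand lies in $[-1,1]$. Thus $H$ is analytic on this strip and $|H|\le1/\cos1<2$. Cauchy's estimate gives $|H^{(r)}(z)|/r!\le2(2Q)^r$ at every real $z$.

Write $\xi_--m_t=\eta l+\Delta(v)$. By (B.3), $\Delta$ is an affine function of $v=(v_0,\dots,v_d)$ whose coefficients have absolute sum at most $\eta Q^7$. Put $\vartheta=2\eta Q^8\le\eta^{1/2}$. The Taylor polynomial
$$
H_c(v)=\sum_{r=0}^c\frac{H^{(r)}(\eta l)}{r!}\Delta(v)^r
$$
has coefficients of absolute sum at most $2\sum_r\vartheta^r\le4$. It differs from $H(\xi_--m_t)$ by at most $\tau:=4\vartheta^{c+1}$.

The function $(H_c+\tau)/(1+2\tau)$ lies in $[0,1]$ for every prefix and is within $2\tau$ of the conditional probability under $P^\flat$. It is linear in the features (3.1). It therefore defines a law $P^\sharp$ that satisfies (3.2) exactly, with
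$$
L\le Q^6\eta^{-2},\qquad D\le Q^{c+2}\eta^{-1},\qquad B=Q^2\eta^{-1}.
$$
By sequential coupling, the law of $\mathrm{enc}(X)$ is within $\tau_1$ of $P^\sharp$, where $\tau_1$ is $2L\tau$ plus a negligible term. This holds for every component.

*(iii) Training.* Run the algorithm of Theorem A.1 on the encoded pairs. Since $LDBk/(\gamma\varepsilon)\le Q^{c+11}\eta^{-4}\le\eta^{-5}$, it uses at most $N=\eta^{-5C_0}$ pairs. Our choice of $c$ gives
$$
NL\tau\le4\eta^{-5C_0-3+(c+1)/2}=4\eta,
$$
and hence $N\tau_1\le\varepsilon/5$. The training sample is within $2N\tau_1$ of a sample from the model with components $P_i^\sharp$. The risk $\mathcal R^\sharp$ of the output $\widehat\Pi^\sharp$ in that model thus satisfies $\mathbb E\,\mathcal R^\sharp\le\varepsilon+2N\tau_1$.

*(iv) Decoding.* Put $S=S_{T+1}$ and $V_*=V_{T+1}=(\Sigma^{-1}+Q^4I)^{-1}$. Then
$$
V_*(\Sigma^{-1}\mu+S)-Q^{-4}S=V_*\Sigma^{-1}(\mu-Q^{-4}S),\qquad Q^4V_*-I=-V_*\Sigma^{-1}.
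$$
Also $\|V_*\Sigma^{-1}\|\le\kappa Q^{-4}$ and $\mathbb E\|\mu-Q^{-4}S\|\le\sqrt{2d\kappa}$. By (B.1), the final posterior (B.2) is at expected distance at most $\varepsilon/2$ from $\mathcal N(Q^{-4}S,Q^{-4}I)$. Replacing $S$ by $\bar S_{T+1}$ has a negligible effect. So, under every component, the laws of $(X,Y)$ and $(\mathrm{dec}(Y),Y)$ differ by at most $\varepsilon$.

Define $\widehat\Pi$ by encoding $X$ as $Y$, drawing $\widehat Y'$ from $\widehat\Pi^\sharp(Y,\cdot)$, and decoding $\widehat Y'$. With $Y'=\mathrm{enc}(X')$, the successive distances between the laws of
$$
(X,\mathrm{dec}\,\widehat Y'),\quad(\mathrm{dec}\,Y,\mathrm{dec}\,\widehat Y'),\quad(\mathrm{dec}\,Y,\mathrm{dec}\,Y'),\quad(X,X')
$$
are at most $\varepsilon$, $\mathcal R^\sharp+3\tau_1$ and $2\varepsilon$. Thus $\mathbb E\,\mathcal R(\widehat\Pi)\le5\varepsilon$ at cost $Q^{O(1)}$. It remains to replace $\varepsilon$ by $\varepsilon/5$. ∎

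## C Arbitrary Gaussian components

**Assumption 3.** Model (2.1) holds with exact pairs and $\kappa$-regular components.

**Theorem C.1.** *Under Assumption 3, there is an estimator with $\mathbb E\,\mathcal R(\widehat\Pi)\le\varepsilon$. Its training and sampling costs are $\mathrm{poly}(d,k,1/\varepsilon,\log\kappa)$.*

Write $\bar x=(1,x)$. For a nondegenerate Gaussian $F$, put
$$
\mathsf M(F)=\mathbb E_F[\bar X\bar X^\top],\qquad \rho_F(x)=\bar x^\top\mathsf M(F)^{-1}\bar x.
$$
Two Gaussians are *$K$-close* if $K^{-1}\mathsf M(F)\preceq\mathsf M(F')\preceq K\mathsf M(F)$. This relation is symmetric and affine invariant, and its constants multiply along chains. If $F=\mathcal N(\mu,\Sigma)$, the lower right blocks of $\mathsf M(F)$ and its inverse are $\Sigma+\mu\mu^\top$ and $\Sigma^{-1}$. Hence a Gaussian that is $K$-close to $\mathcal N(0,I)$ is $K$-regular. Conversely, direct computation shows that a $K$-regular Gaussian is $3K^2$-close to $\mathcal N(0,I)$.

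Let $p_i$ be the density of $P_i$, and put
$$
\mathcal R_i(\widehat\Pi)=\int\mathrm{TV}\big(\widehat\Pi(x,\cdot),\Pi(x,\cdot)\big)P_i(dx).
$$
Given $\alpha\in(0,1)$, a component is *heavy* if $w_i\ge\alpha$. None of the constants in the following lemmas depends on $\kappa$.

**Lemma C.2.** *(i) A real Gaussian variable $Z$ with $\mathbb EZ^2>0$ satisfies $\mathbb P(|Z|\le u)\le3u/\sqrt{\mathbb EZ^2}$.*

*(ii) If $\Lambda$ is the least number with $\mathsf M(F')\preceq\Lambda\mathsf M(F)$, then*
$$
F'(\rho_F>t)\le(d+1)\Lambda/t,\qquad F'(\rho_F\le t)\le3\sqrt{t/\Lambda}.
$$

*(iii) If $F$ and $F'$ are not $K$-close, their densities satisfy $\int\min(f,f')\le(d+4)K^{-1/3}$.*

*Proof.* (i) Let $Z\sim\mathcal N(m,\sigma^2)$ with $m^2+\sigma^2=1$. We may assume $u<1/3$. If $\sigma^2\ge1/2$, the density is at most one. Otherwise $|m|>1/\sqrt2$, so $[-u,u]$ is at distance at least $1/3$ from $m$. There the density is at most $3/\sqrt{2\pi e}<1$, whatever $\sigma$ is.

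(ii) The first bound is Markov's inequality. For the second, choose $v$ with $v^\top\mathsf M(F)v=1$ and $v^\top\mathsf M(F')v=\Lambda$. Then $(v^\top\bar x)^2\le\rho_F(x)$, and (i) applies.

(iii) By symmetry, assume $\Lambda>K$. The integral is at most $F'(\rho_F\le t)+F(\rho_F>t)$. Apply (ii) with $t=K^{1/3}$. ∎

**Lemma C.3.** *Given a frame $F$, $K\ge1$ and $\delta\in(0,1)$, a local fit can be computed at cost $\mathrm{poly}(d,k,K,1/\alpha,1/\delta)$ such that $\mathbb E\,\mathcal R_i(\widehat\Pi_F)\le\delta$ for every heavy $P_i$ that is $K$-close to $F$.*

*Proof.* Assume $F=\mathcal N(0,I)$ and fix such an $i$. With $s_0$ a large universal constant, set
$$
\delta'=\frac{\alpha\delta}{2k+15},\qquad K'=4K\Big(\frac{d+4}{\delta'}\Big)^3,\qquad s=\max\Big\{s_0,\frac{4dkK'^3}{\alpha\delta'}\Big\}.
$$
The retained pairs of Subsection 3.3 are exact. Their weights $\widetilde w_j$ are proportional to $w_jc_j^2$, where $c_j=\mathbb E_j\chi$. Their components $\widetilde P_j$ have parameters
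$$
\widetilde\mu_j=(I+\Sigma_j/s)^{-1}\mu_j,\qquad\widetilde\Sigma_j=(\Sigma_j^{-1}+I/s)^{-1}+I/s.
$$
Let $\widetilde p_j$ be the densities and $\widetilde\Pi$ the conditional kernel of this mixture.

*Comparison of $\widetilde\Pi$ with $\Pi$.* Call $j$ *near* if $P_j$ is $K'$-regular, and *far* otherwise. The index $i$ is near. For near $j$,
$$
1-c_j\le\frac{(d+1)K'}{2s},\qquad\|\widetilde\mu_j-\mu_j\|\le\frac{K'^{3/2}}s,\qquad\|\widetilde\Sigma_j-\Sigma_j\|\le\frac{2K'^2}s.
$$
Hence $c_j\ge1-\delta'$ and, by (B.1), $\mathrm{TV}(\widetilde P_j,P_j)\le\delta'$.

For far $j$, the law $\widetilde P_j$ is not $(K'/4)$-regular. Indeed, an eigenvalue of $\Sigma_j$ outside $[1/K',K']$ gives an eigenvalue of $\widetilde\Sigma_j$ outside $[2/K',K'/2]$. If there is no such eigenvalue, then $\|\widetilde\mu_j\|^2\ge\|\mu_j\|^2/4>K'/4$. Thus neither $P_j$ nor $\widetilde P_j$ is $K'/(4K)$-close to $P_i$. Lemma C.2(iii) gives
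$$
\int\min(p_i,p_j)\le\delta',\qquad\int\min(p_i,\widetilde p_j)\le\delta'.
$$

Consider the measures
$$
f_x=\sum_{j\text{ near}}w_jp_j(x)P_j,\qquad\widetilde f_x=\sum_{j\text{ near}}w_jc_j^2\,\widetilde p_j(x)\widetilde P_j.
$$
They satisfy $|f_x|\ge\alpha p_i(x)$ and $\int\|f_x-\widetilde f_x\|_1dx\le6\delta'$. Adding the far terms and normalizing gives $\Pi(x,\cdot)$ and $\widetilde\Pi(x,\cdot)$. Compare both with $f_x/|f_x|$, using (A.2) and $\mathrm{TV}\le1$. This yields
$$
\alpha\,p_i(x)\,\mathrm{TV}\big(\Pi(x,\cdot),\widetilde\Pi(x,\cdot)\big)\le\|f_x-\widetilde f_x\|_1+\sum_{j\text{ far}}\big[\min(p_i,p_j)+\min(p_i,\widetilde p_j)\big](x).
$$
After integration,
$$
\int\mathrm{TV}\big(\Pi(x,\cdot),\widetilde\Pi(x,\cdot)\big)P_i(dx)\le(2k+6)\delta'/\alpha. \tag{C.1}
$$

*Estimation of $\widetilde\Pi$.* Both the retention probability and $\widetilde w_i$ are at least $\alpha/4$. For all $j$, we have $I/s\preceq\widetilde\Sigma_j\preceq2sI$ and
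$$
c_j\le\exp\big(-\tfrac12\mu_j^\top(\Sigma_j+sI)^{-1}\mu_j\big)\le\exp\big(-\|\widetilde\mu_j\|^2/(2s)\big).
$$
The components $\widetilde P_j$ that are not $s^2$-regular therefore have total weight at most $4e^{-s}/\alpha$.

Apply Theorem B.1 with parameters $\kappa=s^2$, $\gamma=1$ and accuracy $\alpha\delta'$. It uses $N=s^{O(1)}$ retained pairs. Deleting the irregular components changes the expected risk by at most $4(N+2)e^{-s}/\alpha\le\alpha\delta'/2$. We abort and return a fixed kernel if $\lceil8N/(\alpha^2\delta')\rceil$ raw pairs do not supply $N$ retained ones. This bounds the cost for every frame. In the present case it occurs with probability at most $\alpha\delta'/2$, by Markov's inequality.

The expected risk in the retained mixture is thus at most $2\alpha\delta'$. The expected error with respect to $\widetilde\Pi$ is then at most $8\delta'$ when averaged over $\widetilde P_i$, and at most $9\delta'$ when averaged over $P_i$. Adding (C.1) proves the lemma. ∎

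**Lemma C.4.** *Given at most $m$ frames, $K_1\ge1$ and $\delta\in(0,1)$, an estimator can be computed at cost $\mathrm{poly}(d,k,m,K_1,1/\alpha,1/\delta)$ such that $\mathbb E\,\mathcal R_i(\widehat\Pi)\le\delta$ for every heavy $P_i$ that is $K_1$-close to some frame in the list.*

*Proof.* Set
$$
t=3(d+1)K_1/\delta,\qquad\Lambda_0=81tm^2/\delta^2,\qquad K_2=K_1^2\Lambda_0.
$$
For each frame, compute the local fit of Lemma C.3 with parameters $K_2$ and $\delta/(3m)$. Say that $F$ *covers* $x$ if $\rho_F(x)\le t$. Given $x$, select the first covering frame $F$ such that
$$
\mathsf M(F)\preceq K_1\Lambda_0\,\mathsf M(F')\quad\text{for every covering frame }F', \tag{C.2}
$$
and draw from $\widehat\Pi_F(x,\cdot)$. Return a fixed point if there is no such frame.

Let $F_0$ in the list be $K_1$-close to $P_i$, and let $x\sim P_i$. By Lemma C.2(ii) and a union bound, with probability at least $1-2\delta/3$, $F_0$ covers $x$ and every covering frame $F'$ satisfies $\mathsf M(P_i)\preceq\Lambda_0\mathsf M(F')$. On this event, $F_0$ satisfies (C.2), so some frame $F$ is selected. It obeys
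$$
\Lambda_0^{-1}\mathsf M(P_i)\preceq\mathsf M(F)\preceq K_1\Lambda_0\mathsf M(F_0)\preceq K_2\mathsf M(P_i).
$$
Therefore $\mathcal R_i(\widehat\Pi)\le2\delta/3+\sum_F\mathcal R_i(\widehat\Pi_F)$, where the sum runs over the frames that are $K_2$-close to $P_i$. Taking expectations completes the proof. ∎

From now on, fix
$$
K_0=\big(8k(d+1)(d+4)/\alpha\big)^3,\qquad K_1=1152(d+1)^4K_0.
$$

**Lemma C.5.** *Suppose that $P_i$ is heavy and $\mathcal R_i(\widehat\Pi)\le1/(8(d+1))$. Draw $x\sim P$, and then draw $y_0,\dots,y_d$ independently from $\widehat\Pi(x,\cdot)$. With probability at least $\alpha/2$, the Gaussian $F$ defined by $\mathsf M(F)=(d+1)^{-1}\sum_l\bar y_l\bar y_l^\top$ is nondegenerate and $(K_1/2)$-close to $P_i$.*

*Proof.* Condition on $x$ having label $i$, an event of probability at least $\alpha$. Replacing $\widehat\Pi$ by $\Pi$ changes the law of the draws by at most $1/8$. Since the pairs are exact, $\pi_j=w_jp_j/\sum_lw_lp_l$, and so $p_i\pi_j\le\min(p_i,p_j)/\alpha$. By Lemma C.2(iii), except with probability $1/8$, all $d+1$ draws come from components that are $K_0$-close to $P_i$.

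Condition on such labels, and choose coordinates in which $P_i=\mathcal N(0,I)$. Markov's inequality gives $\mathrm{tr}\,\mathsf M(F)\le8(d+1)K_0$, except with probability $1/8$.

For each $l$, let $v_l$ be a unit vector orthogonal to the other $\bar y$'s, chosen as a function of them. Conditionally on those vectors, $v_l^\top\bar y_l$ is Gaussian with second moment at least $1/K_0$. By Lemma C.2(i), except with probability $1/8$,
$$
|v_l^\top\bar y_l|\ge\frac1{24(d+1)\sqrt{K_0}}\qquad\text{for all }l.
$$
The matrix $A$ with rows $\bar y_l^\top$ is then invertible, and its inverse has columns $v_l/(v_l^\top\bar y_l)$. Hence
$$
\|\mathsf M(F)^{-1}\|\le(d+1)\|A^{-1}\|_F^2\le576(d+1)^4K_0=K_1/2.
$$
The four exceptional probabilities sum to $1/2$. ∎

*Proof of Theorem C.1.* Put $l_*=\lceil2\log_2\kappa\rceil+1$. Let $\sigma_l^2=\kappa2^{-l}$ for $0\le l<l_*$, and $\sigma_{l_*}=0$. Adding independent noise to the data simulates exact pairs with components
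$$
P_i^{(l)}=\mathcal N(\mu_i,\Sigma_i+\sigma_l^2I).
$$
Consecutive laws $P_i^{(l)}$ and $P_i^{(l+1)}$ are 2-close. For the last transition, this uses $\sigma_{l_*-1}^2I\preceq\kappa^{-1}I\preceq\Sigma_i$. After scaling by $\kappa^{-1/2}$, every $P_i^{(0)}$ is 2-regular. It is therefore 12-close to $\mathcal N(0,\kappa I)$.

Choose
$$
\alpha=\frac\varepsilon{4k},\qquad\delta_0=\frac\varepsilon{8kl_*},\qquad\delta=\frac{\delta_0}{8(d+1)},\qquad m=\Big\lceil\frac2\alpha\log\frac1{\delta_0}\Big\rceil.
$$
Call a list *good at level $l$* if every heavy $P_i^{(l)}$ is $K_1$-close to one of its frames. The list consisting of $\mathcal N(0,\kappa I)$ alone is good at level $0$.

At level $l$, apply Lemma C.4 to the current list with fresh data. If $l<l_*$, form the next list by repeating the construction of Lemma C.5 independently $m$ times, discarding singular frames.

Suppose that the current list is good, and let $i$ be heavy. By Markov's inequality, the hypothesis of Lemma C.5 fails with probability at most $\delta_0$. When it holds, the probability that no new frame is $(K_1/2)$-close to $P_i^{(l)}$ is at most $(1-\alpha/2)^m\le\delta_0$. A frame that is $(K_1/2)$-close to $P_i^{(l)}$ is $K_1$-close to $P_i^{(l+1)}$. The same constant $K_1$ thus serves at every level, and all the lists are good except with probability $2k\delta_0l_*=\varepsilon/4$.

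Return the estimator obtained at level $l_*$. The components that are not heavy have total weight at most $k\alpha=\varepsilon/4$. Since $\mathcal R=\sum_iw_i\mathcal R_i$,
$$
\mathbb E\,\mathcal R(\widehat\Pi)\le\varepsilon/4+\varepsilon/4+\delta\le\varepsilon.
$$
There are $l_*+1$ levels. Each costs $\mathrm{poly}(d,k,m,K_1,1/\alpha,1/\delta)$, which is polynomial in $d$, $k$, $1/\varepsilon$ and $\log\kappa$. ∎
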